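\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\AL}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ddt}{\frac{\D}{\D t}\Big|_{t=0}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\title[Margulis spacetimes with arbitrary linear holonomy]
{Properness and topology of Margulis spacetimes with arbitrary linear holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be any nonelementary discrete group of isometries of $\HH^2$,
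not necessarily finitely generated. We prove that an affine deformation of
$\Gamma$ acts properly on Minkowski space $\RR^{2,1}$ if and only if, up to
sign, it comes from a smooth, contracting, coercive vector field over the
interior of the convex core. Equivalently, the Margulis invariants of the
closed geodesics meeting any given compact part of this interior tend to
infinity. For finitely generated $\Gamma$, cusps allowed, the field can be
chosen uniformly contracting on all of $\HH^2$; in general it cannot.
There are two applications.
(1)~Fibration: every Margulis spacetime, of finite or infinite type, is a
bundle of timelike lines over the associated surface.
(2)~Crooked planes: the Drumm--Goldman conjecture holds for all finitely
generated groups, including those with parabolic elements.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=\mathrm{PGL}_2(\RR)$ be the isometry group of the hyperbolic plane
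$\HH^2$. Its Lie algebra $\g$, the space of Killing fields of $\HH^2$, is a
model of the Minkowski space $\RR^{2,1}$, with orientation-preserving
isometry group $G\ltimes\g$. Given a subgroup $\Gamma\subset G$, a
\emph{cocycle} is a map $u:\Gamma\to\g$ such that
$$\gamma\bullet Y:=\gamma Y\gamma^{-1}+u(\gamma)$$
defines an action of $\Gamma$ on $\g$. We write $\Gamma^u$ for the resulting
affine group. Throughout the paper, \emph{$\Gamma$ is discrete and
nonelementary}. If $\Gamma$ is torsion-free and $\Gamma^u$ acts properly,
the flat Lorentzian manifold $\Gamma^u\backslash\RR^{2,1}$ is called a
\emph{Margulis spacetime}, after the first examples \cite{mar}. By work of
Fried--Goldman \cite{fg} and Mess \cite{mes} (see \cite[\S1.1]{dgk2}), every
complete flat Lorentzian $3$-manifold whose fundamental group is finitely
generated and not virtually solvable has this form, and the surface
$S:=\Gamma\backslash\HH^2$ is noncompact.

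\subsection{Known properness criteria}

A cocycle is also an infinitesimal deformation of $S$. Call $\gamma\in G$
\emph{hyperbolic} if its translation length $\lambda(\gamma)$ is positive
(glide reflections are included). By Goldman--Margulis \cite{gm}, the
\emph{Margulis invariant} of a hyperbolic element $\gamma\in\Gamma$ is
$$\alpha(\gamma):=\ddt\lambda\big(e^{tu(\gamma)}\gamma\big).$$
A vector field $X$ on a $\Gamma$-invariant subset of $\HH^2$ is
\emph{equivariant} if $X=\gamma_*X+u(\gamma)$ for all $\gamma\in\Gamma$. We
write $d'_X(p,q)$ for the rate of change of $d(p,q)$ when $p$ and $q$ move
with velocities $X(p)$ and $X(q)$. The field is \emph{$k$-lipschitz} if
$d'_X\le k\,d$.

Suppose that $\Gamma$ is convex cocompact. The main theorem of
Danciger--Gu\'eritaud--Kassel \cite[Th.\,1.1]{dgk1} says that, up to the
sign of $u$, properness is equivalent to each of the following:
\begin{itemize}
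\item[(A)] some equivariant vector field on $\HH^2$ is $k$-lipschitz with $k<0$;
\item[(B)] $\sup\alpha(\gamma)/\lambda(\gamma)<0$, where $\gamma$ ranges over
the hyperbolic elements.
\end{itemize}
Criterion (B) is due to Goldman--Labourie--Margulis \cite{glm}. For finitely
generated groups with parabolic elements, Choi--Drumm--Goldman \cite{cdg}
obtained a criterion which combines sign conditions on $\alpha$ and on the
parabolic invariants of \cite{cd} with a bound as in (B) for the closed
geodesics avoiding any given cusp neighborhoods. An extension of (A) and (B)
to these groups was announced in \cite[\S1.1]{dgk2}; to our knowledge it has
not appeared. All these results and announcements assume that $\Gamma$ is
finitely generated.

\subsection{A properness criterion for all discrete groups}

Let $\Lambda\subset\partial\HH^2$ be the limit set of $\Gamma$, let
$U\subset\HH^2$ be the interior of its convex hull, and fix $o\in U$. Let
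$X$ be a smooth vector field on an open convex set $\Omega\supset U$. We
call $X$ \emph{contracting} if $\ip{\nabla_yX}{y}<0$ for all nonzero tangent
vectors $y$, and \emph{coercive} if $d'_X(o,q)\to-\infty$ as $q$ leaves
every compact subset of $\Omega$. We write $\gamma\to\infty$ when $\gamma$
leaves every finite subset of $\Gamma$.

\begin{Theorem}\label{thm:main}
Let $\Gamma$ be any nonelementary discrete subgroup of $G$ and $u$ a
cocycle. Then $\Gamma^u$ acts properly on $\RR^{2,1}$ if and only if one of
$u,-u$ satisfies the following equivalent conditions.
\begin{enumerate}
\item \emph{(Contracting field)} There is a smooth equivariant vector field
on $U$ which is contracting and coercive.
\item \emph{(Contraction of closed geodesics)} $\alpha(\gamma_n)\to-\infty$
for every sequence of distinct hyperbolic elements $\gamma_n\in\Gamma$ whose
axes all meet one compact subset of $U$.
\item \emph{(Contraction of an orbit)}
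$\ddt d(o,e^{tu(\gamma)}\gamma o)\to-\infty$ as $\gamma\to\infty$.
\end{enumerate}
Moreover, the action is proper as soon as $|\alpha(\gamma_n)|\to\infty$ for
all sequences as in \emph{(2)}.
\end{Theorem}

No rate of divergence is required. Condition (3) may be seen as an
infinitesimal form of the Benoist--Kobayashi criterion \cite{ben,kob}. For
finitely generated groups a uniform rate is automatic, so that the theorem
of \cite{dgk1} holds unchanged in the presence of cusps.

\begin{Theorem}\label{thm:fg}
If $\Gamma$ is finitely generated, then \emph{(1), (2), (3)} are also
equivalent to \emph{(A)} and to \emph{(B)}, and the field in \emph{(A)} can
be taken smooth.
\end{Theorem}

For infinitely generated groups neither (A) nor (B) is necessary.
Proposition~\ref{prop:example} gives a proper action for which
$\sup\alpha/\lambda=0$ and no equivariant contracting field is defined on
all of $\HH^2$. This is why $U$ replaces $\HH^2$ in Theorem~\ref{thm:main}.

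\subsection{The topology of the quotient}

\begin{Theorem}\label{thm:fib}
Every Margulis spacetime $\Gamma^u\backslash\RR^{2,1}$, with $\Gamma$
finitely generated or not, is a smooth bundle over $\Gamma\backslash U$
whose fibers are complete timelike geodesics. It is diffeomorphic to the
orientation line bundle of $S$, hence to $S\times\RR$ when $S$ is orientable.
\end{Theorem}

For convex cocompact $\Gamma$ such a fibration was found in \cite{dgk1}.
Tameness was proved independently in \cite{cg}, and extended to all finitely
generated groups in \cite{cdg}. We know of no earlier result describing the
topology in the infinitely generated case.

\subsection{Fundamental domains}

Drumm \cite{dru} constructed Margulis spacetimes from polyhedra bounded by
piecewise linear surfaces called \emph{crooked planes}, and Drumm--Goldman
\cite{dg1} conjectured that all those of finite type arise in this way.

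\begin{Theorem}\label{thm:crooked}
If $\Gamma$ is finitely generated and torsion-free and $\Gamma^u$ acts
properly on $\RR^{2,1}$, then $\Gamma^u$ has a fundamental domain bounded by
finitely many pairwise disjoint crooked planes.
\end{Theorem}

This was proved in rank two by Charette--Drumm--Goldman (see \cite{chdg} and
its references), and for convex cocompact $\Gamma$ in \cite{dgk2}, by means
of the arc complex. Danciger--Gu\'eritaud--Kassel have announced the general
case, but we are not aware of a written proof, and Choi \cite{cho} still
treats it as a conjecture in June 2026. Our argument is variational and
handles cusps and funnels together.

\subsection{From orbits to vector fields}

For $p,r\in\HH^2$ with $\gamma p\ne r$, set
$$\delta_\gamma(p,r):=\ddt d\big(r,e^{tu(\gamma)}\gamma p\big).$$
We say that $u$ \emph{contracts orbits in} $\Omega$ if
$\delta_\gamma(p,r)\to-\infty$ as $\gamma\to\infty$, for all
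$p,r\in\Omega$. The following result takes the place of the maximally
stretched laminations of \cite{dgk1}.

\begin{Theorem}\label{thm:field}
Let $\Omega\supset U$ be a $\Gamma$-invariant open convex subset of $\HH^2$.
If $u$ contracts orbits in $\Omega$, then $\Omega$ carries a smooth
equivariant vector field which is contracting and coercive.
\end{Theorem}

The field is a partial gradient, along the diagonal, of an antisymmetric
convex--concave function. The correspondence between such functions and
monotone operators is due to Krauss \cite{kra}; for equivariant extension of
monotone operators by convex analysis, see also \cite{css}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:orbits} we show
that a proper cocycle contracts orbits in $U$, up to sign.
Theorem~\ref{thm:field} is proved in Section~\ref{sec:saddle}, and Theorems
\ref{thm:main}, \ref{thm:fg} and \ref{thm:fib} in Section~\ref{sec:appl}.
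Section~\ref{sec:crooked} contains the proof of Theorem~\ref{thm:crooked}.
None of the earlier properness criteria is used.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Components of vector fields}

We view $\HH^2$ as the future unit hyperboloid in a vector space $V$ of
signature $(2,1)$, so that $\cosh d(p,q)=-\ip pq$. The group $G$ acts
linearly on $V$, and a Killing field is a skew endomorphism $Y$ of $V$, with
$Y(p)=Yp$. Ideal points are represented by future null vectors. For
$\Omega\subset\HH^2$ open and convex, $\widehat\Omega:=\RR_{>0}\,\Omega$ is
an open convex cone.

The \emph{component} of a vector field along an oriented line, at a point of
that line, is its scalar product with the unit tangent vector $y$. The
number $d'_X(p,q)$ is the component at $q$ minus the component at $p$, along
the line from $p$ to $q$. Thus
\begin{equation}\label{eq:dprime}
d'_X(p,q)=-\frac{\ip{X(p)}{q}+\ip{X(q)}{p}}{\sinh d(p,q)},
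\end{equation}
and $d'_X(p,q)=\int_{[p,q]}\ip{\nabla_yX}{y}$ when $X$ is smooth. If $X$ is
also equivariant, the function $\ip{\nabla_yX}{y}$ is $\Gamma$-invariant.

A Killing field $Y$ has constant component along the line from
$\xi\in\partial\HH^2$ to $x\in\partial\HH^2$, namely
$$Y[\xi,x]:=\frac{\ip{Y\xi}{x}}{|\ip{\xi}{x}|}=-Y[x,\xi].$$
In the upper half-plane $Y=A(z)\partial_z$, where $A$ is a real polynomial
of degree $\le2$. Evaluating on a vertical line, or at the top of a
semicircle, gives
\begin{equation}\label{eq:comp}
Y[\infty,x]=-A'(x),\qquad Y[\xi,x]=A'(\xi)+\frac{2A(\xi)}{x-\xi}
\quad(\xi\in\RR).
\end{equation}

\subsection{Variation of displacements}\label{subsec:delta}

The number $\delta_\gamma(p,r)$ is the component of $u(\gamma)$ along the
line from $r$ to $\gamma p$. Hence, for every equivariant field $X$ defined
at $p$ and $r$ and every $Y\in\g$,
\begin{align}
|\delta_\gamma(p,r)-d'_X(r,\gamma p)|&\le\|X(p)\|+\|X(r)\|,\label{eq:deltaX}\\
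|\delta_\gamma(p,r)|&\le\|Y(p)\|+\|(\gamma\bullet Y)(r)\|.\label{eq:deltaY}
\end{align}
If $p$ lies on the axis of a hyperbolic element $\gamma$, then
\begin{equation}\label{eq:alpha}
\alpha(\gamma)=\delta_\gamma(p,p),
\end{equation}
because $\lambda(g)\le d(p,gp)$ with equality at $g=\gamma$.

We represent elements of $G$ by $2\times2$ matrices of determinant $\pm1$,
with Hilbert--Schmidt norm $\|\cdot\|$. We have
$\delta_\gamma(p,r)\sinh d(r,\gamma p)=-\ip{u(\gamma)\gamma p}{r}$, and
$\sinh d(r,\gamma p)$ is comparable to $\|\gamma\|^2$ as $\gamma\to\infty$,
uniformly for $p,r$ in a compact set. So $u$ contracts orbits in $\Omega$
exactly when
\begin{equation}\label{eq:bilinear}
\frac{\ip{u(\gamma)\gamma p}{r}}{\|\gamma\|^2}\longrightarrow+\infty
\qquad\text{for all }p,r\in\Omega.
\end{equation}
This expression is bilinear in $(p,r)$, and a compact subset of an open
convex set $\Omega$ lies in a polygon with vertices in $\Omega$. Therefore
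\emph{the divergence of $\delta_\gamma(p,r)$ is automatically uniform on
compact subsets of $\Omega\times\Omega$.}

\section{Proper actions contract orbits}\label{sec:orbits}

In this section elements of $\g$ are traceless $2\times2$ matrices, and we
set $\gamma':=u(\gamma)\gamma$. The cocycle condition becomes
$(gh)'=g'h+gh'$.

\begin{Lemma}\label{lem:norm}
If $\Gamma^u$ acts properly, then $\|\gamma'\|/\|\gamma\|\to\infty$ as
$\gamma\to\infty$.
\end{Lemma}

\begin{proof}
Write $\gamma=k_1\operatorname{diag}(s,s^{-1})k_2$ with
$k_i\in\mathrm O(2)$ and $s\ge1$, and
$k_1^{-1}u(\gamma)k_1=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$.
Then $|a|$, $|c|$ and $|b|/s^2$ are at most $\sqrt2\,\|\gamma'\|/\|\gamma\|$.
For
$Y=k_2^{-1}\left(\begin{smallmatrix}0&-b/s^2\\0&0\end{smallmatrix}\right)k_2$
we get
$\gamma\bullet Y=k_1\left(\begin{smallmatrix}a&0\\c&-a\end{smallmatrix}\right)k_1^{-1}$.
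So both $Y$ and $\gamma\bullet Y$ have norm at most $3\|\gamma'\|/\|\gamma\|$.
\end{proof}

The next statement is the opposite sign lemma of Margulis \cite{mar}. We
include a short proof.

\begin{Lemma}\label{lem:sign}
If $\Gamma^u$ acts properly, then $\alpha$ does not take both a positive and
a negative value.
\end{Lemma}

\begin{proof}
Suppose $\alpha(g)>0>\alpha(h)$. We may assume that the dominant eigenvalue
of $g_t=e^{tu(g)}g$ is $\mu_t=e^{\lambda(g_t)/2}$. If $\Pi_t$ is its
spectral projector, then
$g_t^m=\mu_t^m\big(\Pi_t+(\pm\mu_t^{-2})^m(1-\Pi_t)\big)$. Define
$\nu_t,\Theta_t$ similarly for $h$. Replacing $h$ by $h^{-1}$ preserves
$\alpha(h)$ and changes $\Theta_0$ into $1-\Theta_0$, so we may assume
$\Pi_0\Theta_0\ne0$. As $m,n\to+\infty$,
$$\frac{g^mh^n}{\mu_0^m\nu_0^n}\to\Pi_0\Theta_0,\qquad
\frac{(g^mh^n)'}{\mu_0^m\nu_0^n}
=\frac{m\alpha(g)+n\alpha(h)}2\,\big(\Pi_0\Theta_0+o(1)\big)+O(1).$$
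Keeping $m\alpha(g)+n\alpha(h)$ bounded contradicts Lemma~\ref{lem:norm}.
\end{proof}

\begin{Proposition}\label{prop:orbits}
If $\Gamma^u$ acts properly, then $u$ or $-u$ contracts orbits in $U$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:sign} we may assume $\alpha\le0$. An element with
$|\tr\gamma|>2$ is hyperbolic, and $|\tr\gamma|$ equals
$2\cosh(\lambda(\gamma)/2)$ or $2\sinh(\lambda(\gamma)/2)$. Hence
\begin{equation}\label{eq:trace}
\tr(\gamma)\,\tr(\gamma')\le0\qquad\text{whenever }|\tr\gamma|>2.
\end{equation}
It suffices to check \eqref{eq:bilinear} along sequences $\gamma_n\to\infty$
for which $\gamma_n/\|\gamma_n\|$ and $\gamma_n'/\|\gamma_n'\|$ converge, to
nonzero matrices $m$ and $w$ respectively.

Fix $g\in\Gamma$. If $\tr(gm)\ne0$, then \eqref{eq:trace} applies to
$g\gamma_n$ for large $n$. Divide by $\|\gamma_n\|\,\|\gamma_n'\|$. The first
term of $(g\gamma_n)'=g'\gamma_n+g\gamma_n'$ becomes negligible by
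Lemma~\ref{lem:norm}, and we obtain
$$\tr(gm)\,\tr(gw)\le0 .$$
This also holds if $\tr(gm)=0$.

Identify $\partial\HH^2$ with $\mathbb P(\RR^2)$ and let
$[x],[y]\in\Lambda$. Since $\Gamma$ is nonelementary, there are
$g_i\in\Gamma$ with $g_io\to[x]$ and $g_i^{-1}o\to[y]$. A subsequence of
$g_i/\|g_i\|$ converges to a nonzero multiple of the endomorphism
$z\mapsto\det(z,y)\,x$. Therefore
\begin{equation}\label{eq:Phi}
\Phi(x,y):=\det(mx,y)\,\det(wx,y)\le0\qquad\text{for all }[x],[y]\in\Lambda.
\end{equation}

Now identify $V$ with the symmetric $2\times2$ matrices, with quadratic form
$-\det$, so that $-2\ip{xx^T}{yy^T}=\det(x,y)^2$. Points $p,r\in U$ are
finite sums $p=\sum_ix_ix_i^T$ and $r=\sum_jy_jy_j^T$ with
$[x_i],[y_j]\in\Lambda$. As $\widehat U$ is open, we can arrange that at
least three of the $[x_i]$ are distinct, and likewise for the $[y_j]$.
Differentiating
$\cosh d(r,\gamma p)=\frac12\sum_{i,j}\det(\gamma x_i,y_j)^2$ shows that the
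quantity in \eqref{eq:bilinear}, for $\gamma=\gamma_n$, equals
$$-\frac{\|\gamma_n'\|}{\|\gamma_n\|}\Big(\sum_{i,j}\Phi(x_i,y_j)+o(1)\Big).$$
The polynomial $\Phi$ is nonzero and of bidegree $(2,2)$, so it cannot
vanish on a $3\times3$ grid. By \eqref{eq:Phi} the sum is strictly negative,
and Lemma~\ref{lem:norm} concludes the proof.
\end{proof}

\section{Saddle functions and contracting vector fields}\label{sec:saddle}

In this section we prove Theorem~\ref{thm:field}. We write $p\to\infty$ when
$p$ leaves every compact subset of $\Omega$.

\subsection{A first equivariant map}

\begin{Lemma}\label{lem:a}
There is a continuous map $a:\Omega\to V$ with
$a(\gamma p)=\gamma a(p)+u(\gamma)\gamma p$ for all $\gamma$ and $p$, such that
\begin{equation}\label{eq:a}
\frac{\ip{a(p)}{r}}{\cosh d(p,r)}\longrightarrow+\infty\quad\text{as }p\to\infty,
\end{equation}
uniformly for $r$ in compact subsets of $\Omega$.
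\end{Lemma}

\begin{proof}
Let $\psi\ge0$ be a continuous function whose $\Gamma$-translates form a
locally finite partition of unity on $\Omega$. The vector field
$X_0(p)=\sum_\gamma\psi(\gamma^{-1}p)\,u(\gamma)p$ is equivariant. Put
$\rho(p,r)=\ip{X_0(p)}{r}/\cosh d(p,r)$. Then
$$\rho(\gamma p,r)\ge-\delta_\gamma(p,r)\tanh d(r,\gamma p)-\|X_0(p)\|.$$
Exhaust $\Omega$ by compact sets $K_n\subset\operatorname{int}K_{n+1}$. By
Section~\ref{subsec:delta}, $\rho(p,r)\to+\infty$ as $p\to\infty$ within
$\Gamma K_{n+1}$, uniformly for $r\in K_n$. In particular $\rho\ge-M_n$ on
$\Gamma K_{n+1}\times K_n$ for some $M_n\ge0$. Choose a continuous invariant
function $M\ge0$ with $M\ge M_n+n$ on
$\Gamma K_{n+1}\smallsetminus\Gamma K_n$ for all $n$, and set
$a(p)=X_0(p)-M(p)\,p$. The ratio in \eqref{eq:a} is $\rho(p,r)+M(p)$. For
$r\in K_n$ it is at least $n$ when $p\notin\Gamma K_n$, and also when
$p\in\Gamma K_n$ lies outside a suitable compact set.
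\end{proof}

\subsection{A convex--concave function}

Fix a smooth function $\theta:\RR\to\RR$ with $\theta=0$ on $(-\infty,0]$
and $\theta''>0$ on $(0,\infty)$. For $w\in V$ and $r\in\Omega$ define
$$F(w,r):=\int_\Omega\theta\big(\ip wp-\ip{a(p)}{r}\big)\,\D p,\qquad
W(r):=\{w\in V\mid F(w,r)\le1\},$$
where $\D p$ is the hyperbolic area. By \eqref{eq:a}, when $(w,r)$ stays in
a compact set the integrand is supported in a fixed compact subset of
$\Omega$. So $F$ is smooth, and it is convex in $w$. Where $F>0$, the
argument of $\theta$ is positive on an open set of points $p$. There,
$\nabla_wF$ is future timelike and the Hessian of $F$ in $w$ is positive
definite. The closed convex set $W(r)$ is nonempty, since $F(Cr,r)=0$ for
large $C$. For $q\in\widehat\Omega$, $r\in\Omega$ and $t>0$, set
$$\sigma(q,tr):=t\sup_{w\in W(r)}\ip wq .$$

\begin{Proposition}\label{prop:sigma}
The function $\sigma$ is finite and smooth on
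$\widehat\Omega\times\widehat\Omega$, and homogeneous of degree one in each
variable. Moreover:
\begin{enumerate}
\item[(i)] it is convex in $q$, and $\partial_1^2\sigma(q,r)(y,y)>0$ for
$y\notin\RR q$;
\item[(ii)] it is concave in $r$;
\item[(iii)] $\sigma(\gamma q,\gamma r)=\sigma(q,r)+\ip{u(\gamma)\gamma q}{\gamma r}$;
\item[(iv)] $\sigma(q,o)/\cosh d(o,q)\to+\infty$ as $q\to\infty$ in $\Omega$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Fix $q\in\widehat\Omega$ and $r\in\Omega$. Suppose $w_n\in W(r)$ goes to
infinity, with limit direction $w_\infty$, while $\ip{w_n}{q}$ is bounded
below. Then $\ip{w_\infty}{q}\ge0$. Since $\widehat\Omega$ is open,
$\ip{w_\infty}{\cdot}$ is positive on some closed disk in $\Omega$. This
forces $F(w_n,r)\to\infty$, which is absurd. So the supremum is attained.

A maximizer $w$ is characterized by the Lagrange conditions $F(w,r)=1$ and
$\nabla_wF(w,r)=\tau q$ with $\tau>0$. Because the Hessian $H$ of $F$ in $w$
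is positive definite there, the maximizer is unique and this system is
nondegenerate in $(w,\tau)$. By the implicit function theorem $w=w(q,r)$ is
smooth, hence so is $\sigma$.

(i) As a support function, $\sigma(\cdot,r)$ is convex, with gradient
$w(q,r)$. Differentiate the Lagrange conditions as $q$ moves in the
direction $y$. We find $\ip{\dot w}{q}=0$ and
$H(\dot w,\cdot)=\ip{\dot\tau q+\tau y}{\cdot}$. Thus
$\partial_1^2\sigma(y,y)=\ip{\dot w}{y}=H(\dot w,\dot w)/\tau$. This
vanishes only if $\dot w=0$, and then $y\in\RR q$.

(ii) Let $r=t_1r_1+t_2r_2$ with $r,r_1,r_2\in\Omega$ and $t_1,t_2>0$. The
reverse triangle inequality gives $t_1+t_2\le1$. Since $\theta$ is convex
and $\theta(0)=0$, we have
$\theta(t_1x_1+t_2x_2)\le t_1\theta(x_1)+t_2\theta(x_2)$. Hence
$t_1W(r_1)+t_2W(r_2)\subset W(r)$. So $\sigma(q,\cdot)$ is superadditive,
and being homogeneous it is concave.

(iii) Substituting $\gamma p$ for $p$ and using that $u(\gamma)$ is skew, we
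get $F(\gamma w-u(\gamma)\gamma r,\gamma r)=F(w,r)$. Thus
$W(\gamma r)=\gamma W(r)-u(\gamma)\gamma r$, which gives (iii).

(iv) Work in the Klein model centered at $o$, and let $z$ be a boundary
point of $\Omega$, possibly ideal. Choose a linear form $\ell$ on $V$ which
is positive on $\Omega$ and vanishes at $z$. Given $N$, the inequality
$N\cosh d(o,p)\le\ip{a(p)}{o}$ holds outside a compact subset of $\Omega$.
So for large $C$, the vector $w$ defined by
$\ip w\cdot=-N\ip o\cdot-C\ell$ satisfies $F(w,o)=0$. It follows that
$$\frac{\sigma(q,o)}{\cosh d(o,q)}\ge N-\frac{C\,\ell(q)}{\cosh d(o,q)},$$
and the right-hand side tends to $N$ as $q\to z$. Since $N$ is arbitrary and
the boundary of $\Omega$ in the Klein model is compact, (iv) follows.
\end{proof}

\subsection{Antisymmetrization}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Set $h(q,r):=\frac12(\sigma(q,r)-\sigma(r,q))$. This function is
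antisymmetric. It is still smooth, homogeneous in each variable and concave
in $r$, and it still satisfies (iii). For $q\in\Omega$, define $X(q)\in V$ by
$$\ip{X(q)}{\cdot}=\partial_2h(q,q).$$
Euler's identity gives $\ip{X(q)}{q}=h(q,q)=0$, so $X$ is a smooth vector
field on $\Omega$. Differentiating (iii) in $r$ shows that $X$ is
equivariant.

For $0\ne y\in T_q\HH^2$ we have
$$\ip{\nabla_yX}{y}=\partial_1\partial_2h(q,q)(y,y)+\partial_2^2h(q,q)(y,y).$$
The first term vanishes by antisymmetry. The second equals
$\frac12(\partial_2^2\sigma-\partial_1^2\sigma)(q,q)(y,y)$, which is
negative by (i) and (ii). So $X$ is contracting.

Finally, a concave homogeneous function lies below its differential at any
point. Hence $\ip{X(q)}{o}\ge h(q,o)$, and $\sigma(o,q)\le C\cosh d(o,q)$
for some constant $C$. With (iv), this gives
$\ip{X(q)}{o}/\cosh d(o,q)\to+\infty$ as $q\to\infty$. By
\eqref{eq:dprime}, $X$ is coercive.
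\end{proof}

\section{Applications of Theorem~\ref{thm:field}: properness, fibrations,
and uniform rates}\label{sec:appl}

\subsection{The properness criterion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $u$ contracts orbits in $U$, then (1) holds by Theorem~\ref{thm:field},
and (2) holds by \eqref{eq:alpha} and uniformity on compact sets. Condition
(1) implies (3) by \eqref{eq:deltaX}, and (3) implies properness by
\eqref{eq:deltaY}.

Suppose the action is not proper. Then there are distinct $\gamma_n$ and a
bounded sequence $Y_n\in\g$ with $\gamma_n\bullet Y_n$ bounded. We may
assume $\gamma_n^{\pm1}o\to\xi^\pm\in\Lambda$. The pairs of points of
$\Lambda$ spanning a line that meets $U$ form a nonempty open set. As
$\Gamma$ acts minimally on $\Lambda$, there are $g,h\in\Gamma$ such that
$(h^{-1}\xi^-,g\xi^+)$ is such a pair. For large $n$ the element
$\beta_n=g\gamma_nh$ is hyperbolic, and its axis converges to the
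corresponding line. Since $\beta_n$ maps the bounded sequence
$h^{-1}\bullet Y_n$ to a bounded sequence, $\alpha(\beta_n)$ is bounded by
\eqref{eq:deltaY} and \eqref{eq:alpha}. This proves the last assertion of
the theorem. In particular, (2) implies properness.

Finally, if the action is proper, then $u$ or $-u$ contracts orbits in $U$
(Proposition~\ref{prop:orbits}). If $u$ satisfies (2) or (3), it must be
$u$, since $u$ and $-u$ cannot both satisfy that condition.
\end{proof}

\subsection{Fibrations by timelike lines}

The passage from a contracting field to a fibration follows
\cite[\S6.2]{dgk1}, where the idea is credited to Barbot. Coercivity
replaces the uniform rate.

\begin{proof}[Proof of Theorem~\ref{thm:fib}]
The map $Y\mapsto-Y$ conjugates $\Gamma^u$ to $\Gamma^{-u}$, so we may take
$X$ as in Theorem~\ref{thm:main}.(1). Let $Y\in\g$. At $q$, the component of
$X-Y$ along the ray from $o$ is at most $d'_X(o,q)+\|(X-Y)(o)\|$, which is
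negative outside a compact subset of $U$. So $X-Y$ has winding number one
along a large Jordan curve in $U$, and vanishes at some point
$\varpi(Y)\in U$. As $X-Y$ is contracting, this zero is unique and
nondegenerate. Thus $\varpi:\g\to U$ is smooth and equivariant.

Let $R_q$ be the unit positive infinitesimal rotation about $q$, and $T_q$
the Killing field with value $X(q)$ and zero covariant derivative at $q$.
The fiber $\varpi^{-1}(q)$ is the timelike line $T_q+\RR R_q$, and
$(q,t)\mapsto T_q+tR_q$ is a diffeomorphism $U\times\RR\to\g$. Hence
$\Gamma^u\backslash\g$ is a bundle of affine lines over
$\Gamma\backslash U$. A smooth section identifies it with the bundle of the
lines $\RR R_q$, which is the orientation bundle. Lastly, $S$ is obtained
from the surface with geodesic boundary $\Gamma\backslash\overline U$ by
attaching an exterior collar, so it is diffeomorphic to $\Gamma\backslash U$.
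\end{proof}

\subsection{Finitely generated groups}

We first give model fields for the funnels and the cusps, in the upper
half-plane.

\begin{Lemma}\label{lem:model}
Assume \emph{(3)}, and let $g\in\Gamma$ be $z\mapsto e^\lambda z$ with
$\lambda>0$, or $z\mapsto z+1$. There is a $\langle g\rangle$-equivariant
field $Q$ on $\HH^2$ which differs by a Killing field from
$-\kappa z\log z\,\partial_z$, respectively from $\kappa z^3\partial_z$,
where $\kappa>0$. For a unit vector $y$ at $z=|z|e^{i\vartheta}$,
$$\ip{\nabla_yQ}{y}=-\kappa(1-\vartheta\cot\vartheta),
\quad\text{respectively}\quad\ip{\nabla_yQ}{y}=-2\kappa(\im z)^2.$$
\end{Lemma}

\begin{proof}
In the first case we can write
$u(g)=-\kappa\lambda z\partial_z+Y-gYg^{-1}$ with $\kappa\in\RR$ and
$Y\in\g$, and we take $Q=Y-\kappa z\log z\,\partial_z$. In the second case,
if $u(g)=A(z)\partial_z$, we take $Q=B(z)\partial_z$, where $B$ is a real
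polynomial of degree $\le3$ with $B(z)-B(z-1)=A(z)$. A holomorphic field
$B(z)\partial_z$ stretches the metric $|\D z|/\im z$ at the rate
$\re B'-\im B/\im z$, which gives the formulas. By (3) and
\eqref{eq:deltaX}, $d'_Q(o,g^no)\to-\infty$. Since
$1-\vartheta\cot\vartheta$ is positive (and increasing) on $(0,\pi)$, we
conclude that $\kappa>0$ in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fg}]
(A) implies (B), because $\alpha(\gamma)=d'_X(p,\gamma p)$ for $p$ on the
axis of $\gamma$. (B) implies (2), because $\lambda(\gamma_n)\to\infty$ by
discreteness. It remains to deduce (A) from the fact that $u$ contracts
orbits in $U$. By Selberg's lemma we may assume that $\Gamma$ is
torsion-free and preserves orientation: a field $X$ as in (A) for a
finite-index subgroup $\Gamma'$ yields one for $\Gamma$ by averaging
$\gamma_*X+u(\gamma)$ over $\Gamma/\Gamma'$. Then $S$ has finitely many
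ends, each a funnel or a cusp.

\smallskip\noindent
$\bullet$ \emph{Step 1: $u$ contracts orbits in $\HH^2$.}
Let $X$ be a field on $U$ as in (1). Consider the open
$\varepsilon$-neighborhoods $E$ of the half-planes which make up
$\HH^2\smallsetminus U$. For small $\varepsilon$ these convex sets have
disjoint closures, and the union of their boundaries is a subset of $U$
which is compact modulo $\Gamma$. In suitable coordinates
$E=\{\vartheta>\vartheta_0\}$ with $\vartheta_0>0$. So
Lemma~\ref{lem:model} gives an equivariant field $Q$ on
$\bigcup\overline E$ which is $(-c)$-lipschitz on each $\overline E$, for
some $c>0$. Let $C$ bound $\|X-Q\|$ on $\bigcup\partial E$. Let $\widehat X$
be the discontinuous equivariant field equal to $Q$ on $\bigcup E$ and to
$X$ elsewhere.

Fix $p,r\in\HH^2$. If $r$ and $\gamma p$ lie in the same $E$, then
$d'_{\widehat X}(r,\gamma p)\le-c\,d(r,\gamma p)$. Otherwise, let $s$ be the
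point where $[r,\gamma p]$ leaves the set $E$ containing $r$, or $s=r$ if
there is no such set. Define $s'$ similarly from the other end. Then
$$d'_{\widehat X}(r,\gamma p)\le
-c\,d(r,s)+d'_X(s,s')-c\,d(s',\gamma p)+2C .$$
The points $s,s'$ stay in a subset of $U$ which is compact modulo $\Gamma$.
So $d'_X(s,s')$, which is nonpositive, tends to $-\infty$ when
$d(s,s')\to\infty$, by \eqref{eq:deltaX} and Section~\ref{subsec:delta}. The
largest of the three lengths tends to infinity with $\gamma$. Hence
$d'_{\widehat X}(r,\gamma p)\to-\infty$, and Step~1 follows from
\eqref{eq:deltaX}.

\smallskip\noindent
$\bullet$ \emph{Step 2: a uniform rate.}
Theorem~\ref{thm:field} now gives a contracting equivariant field $X_1$ on
$\HH^2$. By Lemma~\ref{lem:model} there is a smooth equivariant field $Q$,
defined above disjoint neighborhoods of the ends of $S$, with
$\ip{\nabla_yQ}{y}\le-c<0$ for all unit vectors $y$. Let $\chi:S\to[0,1]$ be
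smooth, supported in these neighborhoods, and equal to $1$ outside a compact
set $K$. Consider the equivariant field $X_1+t\chi\,(Q-X_1)$ for $0<t<1$.
Outside $K$ it equals $(1-t)X_1+tQ$, whose stretching rate is at most $-tc$.
Above $K$, its stretching rate has a negative upper bound for small $t$, by
compactness. This proves (A).
\end{proof}

\subsection{An infinitely generated example}

\begin{Proposition}\label{prop:example}
There is a pair $(\Gamma,u)$ satisfying \emph{(3)} for which
$\sup\alpha/\lambda=0$, and for which no equivariant field $X$ defined on
all of $\HH^2$ has $d'_X\le0$.
\end{Proposition}

\begin{proof}
For $n\ge1$ set $c_n^\pm=4n\pm1$ and $\rho_n=e^{-n^2}$. Let $D_n^\pm$ be the
half-disk of center $c_n^\pm$ and radius $\rho_n$. The maps
$\gamma_n(z)=c_n^+-\rho_n^2/(z-c_n^-)$ pair these half-disks and freely
generate a discrete group $\Gamma$. Let $m_n$ be the line from $0$ to
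$4n-2$. These lines cut $\{\re z>0\}\smallsetminus\bigcup D_n^\pm$ into a
region $F_0$ below $m_1$ and regions $F_n$ between $m_n$ and $m_{n+1}$. Set
$$W_n=-n^2z^2\partial_z,\quad T_n=n(z-c_n^+)\partial_z,\quad
u(\gamma_n)=T_n+W_n-\gamma_nW_n\gamma_n^{-1}.$$
The field equal to $\gamma\bullet W_n$ on $\gamma F_n$ is equivariant. It
jumps by $T_n$ on entering $D_n^+$, and by $-(2n-1)z^2\partial_z$ on
crossing $m_n$ outwards.

Let $p=1+i/2\in F_0$. The segment $[p,\gamma p]$ avoids all translates of
$\{\re z\le0\}$, so it crosses finitely many walls, and
$\delta_\gamma(p,p)$ is the sum of the components of the jumps along it. By
\eqref{eq:comp}, each translate of $m_n$ contributes negatively. A line from
$\xi$ to $x$ entering $D_n^+$ receives the contribution
$$T_n[\xi,x]=-n\,\frac{1+t}{1-t},\qquad t=\frac{x-c_n^+}{\xi-c_n^+}.$$
Points of $\Gamma p$ outside $D_n^\pm$ are at Euclidean distance $\ge1$ from
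$c_n^\pm$, so those inside $D_n^+$ are within $\rho_n^2<1/3$ of $c_n^+$.
Since $|z-c_n^+|$ is monotone along lines, we get $|t|\le1/3$, and the
contribution lies in $[-2n,-n/2]$. Hence $-2\delta_\gamma(p,p)$ is at least
the sum of the indices of the letters in the reduced word $\gamma$, which
tends to infinity. By \eqref{eq:deltaY} the action is proper.

The same estimate gives $\alpha(\gamma_n)\in[-2n,-n/2]$, so it is $u$ rather
than $-u$ which satisfies (3). As
$\lambda(\gamma_n)=2\operatorname{arccosh}(1/\rho_n)\ge2n^2$, we have
$\sup\alpha/\lambda=0$.

Now let $r=-1+i$. Up to a term $O(n)$ coming from $T_n$, the number
$\delta_{\gamma_n}(r,r)$ is the sum of the components of $W_n$ along the two
lines from $r$ to $\gamma_n^{\pm1}r$. Both lines converge to the line from
$-1$ to $\infty$, and $W_n[-1,\infty]=2n^2$. So
$\delta_{\gamma_n}(r,r)\sim4n^2$. By \eqref{eq:deltaX},
$d'_X(r,\gamma_nr)\to+\infty$ for every equivariant field $X$ defined at $r$.
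\end{proof}

\section{Margulis spacetimes of finite type have crooked fundamental domains}
\label{sec:crooked}

We now prove Theorem~\ref{thm:crooked}. By Theorem~\ref{thm:fg}, after
changing the sign of $u$ if necessary, there is a smooth equivariant
$k$-lipschitz field $X$ on $\HH^2$ with $k<0$. By \cite{mes}, $S$ is
noncompact.

For a line $e$ of $\HH^2$, with closure $\bar e$ in
$\HH^2\cup\partial\HH^2$, let
$$\mathcal C(e):=\{Z\in\g\mid Zq=-tq\text{ for some }q\in\bar e
\text{ and }t\ge0\}.$$
This is the set of Killing fields with a nonattracting fixed point in
$\bar e$. The \emph{crooked planes} are the sets $Y\pm\mathcal C(e)$ (see
\cite[\S7]{dgk2}); they are properly embedded piecewise linear planes. Each
$Z\ne0$ has a unique nonattracting fixed point
$\pi(Z)\in\HH^2\cup\partial\HH^2$, and $\pi$ is continuous. The two sides of
$\mathcal C(e)$ are the preimages under $\pi$ of the two sides of $\bar e$.

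We shall select a family of lines $e$ and translations $Y_e$ by minimizing a
convex functional. The functional is of the kind used in semi-discrete
optimal transport \cite{aha} and, with antisymmetric potentials, by
Ghoussoub--Moameni \cite{ghm}. Surfaces with horoball-decorated spikes were
used in the study of Margulis spacetimes by Panda \cite{pan}.

\subsection{Ideal vertices}

Let $P\subset\partial\HH^2$ consist of all parabolic fixed points of
$\Gamma$ (the \emph{cusps}) and, for each funnel, of one $\Gamma$-orbit in
the corresponding intervals of $\partial\HH^2\smallsetminus\Lambda$ (the
\emph{spikes}). Let $P_0$ be a finite set of representatives of the orbits
in $P$. Spikes have trivial stabilizers and cusps have parabolic cyclic
ones. As $\Gamma$ is torsion-free, it acts freely on unordered pairs of
distinct points of $P$.

For $\xi\in P$, the set $\AL_\xi=\partial\HH^2\smallsetminus\{\xi\}$ is an
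affine line. We identify it with $\RR$ by placing $\xi$ at $\infty$ in the
upper half-plane, with stabilizer generated by $z\mapsto z+1$ if $\xi$ is a
cusp. By \eqref{eq:comp}, the functions $Y[\xi,\cdot]$ for $Y\in\g$ are
exactly the affine functions on $\AL_\xi$, and $Y[\xi,\cdot]$ is constant if
and only if $Y$ fixes $\xi$. Let $I_\xi$ be the convex hull of
$P\smallsetminus\{\xi\}$ in $\AL_\xi$. For a cusp it is the whole line. For
a spike it is a compact interval, whose endpoints are the two spikes
adjacent to $\xi$.

Choose an invariant family of disjoint closed horoballs $(H_\xi)_{\xi\in P}$
missing $o$. Let $p(\xi,x)$ be the point where the line from $\xi$ to
$x\in\AL_\xi$ leaves $H_\xi$, and let $v(\xi,x)$ be the component of $X$ at
that point. The function $v$ is continuous in $x$. It is \emph{equivariant},
in the sense that
$$v(\gamma\xi,\gamma x)=v(\xi,x)+u(\gamma)[\gamma\xi,\gamma x].$$
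For distinct $\xi,\eta\in P$,
\begin{equation}\label{eq:slack}
v(\xi,\eta)+v(\eta,\xi)=-d'_X\big(p(\xi,\eta),p(\eta,\xi)\big)
\ge|k|\,d(H_\xi,H_\eta).
\end{equation}
Each $I_\xi$ is compact modulo the stabilizer of $\xi$. So by discreteness,
for every $R$ only finitely many orbits of pairs satisfy
$d(H_\xi,H_\eta)\le R$.

At a cusp $\xi$, the field $X$ differs from the model of
Lemma~\ref{lem:model} by a periodic field. Hence
\begin{equation}\label{eq:cusp}
v(\xi,x)=-3\kappa_\xi x^2+(\text{affine})+(1\text{-periodic}),
\qquad\kappa_\xi>0 .
\end{equation}

\subsection{A minimization problem}

Let $\mathscr F$ be the set of equivariant functions $f$ on pairs of
distinct points of $P$ such that $f(\xi,\eta)=-f(\eta,\xi)$. For
$\xi\in P_0$, let $\mu_\xi$ be the uniform probability measure on
$[0,6\kappa_\xi]$ if $\xi$ is a cusp, and the standard Gaussian measure on
$\RR$ if $\xi$ is a spike. Define
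$$L^f_\xi(c):=\sup_{\eta\in P\smallsetminus\{\xi\}}\big(f(\xi,\eta)-c\eta\big),
\qquad J(f):=\sum_{\xi\in P_0}\int L^f_\xi\,\D\mu_\xi\in(-\infty,+\infty].$$
At a cusp, $(f-v)(\xi,\cdot)$ is periodic for every equivariant $f$. So
\eqref{eq:cusp} gives
\begin{equation}\label{eq:period}
f(\xi,\eta+1)-c(\eta+1)=f(\xi,\eta)-(c+6\kappa_\xi)\eta-c+C_\xi,
\end{equation}
with $C_\xi$ independent of $f$, $\eta$ and $c$.

\begin{Lemma}\label{lem:min}
The functional $J$ attains a finite minimum on $\mathscr F$, and a minimizer
satisfies $f\le v+C$ for some constant $C$.
\end{Lemma}

\begin{proof}
Let $M_\xi(f)=\sup_\eta(f-v)(\xi,\eta)$. This supremum may be restricted to
a fixed bounded set of $\eta$. Together with \eqref{eq:cusp}, this yields
\begin{equation}\label{eq:L}
M_\xi(f)-C(1+|c|)\le L^f_\xi(c)\le M_\xi(f)+C(1+c^2),
\end{equation}
with $C$ independent of $f$. For $\gamma\xi\ne\xi$ we have
$M_{\gamma\xi}=M_\xi$, so antisymmetry gives the uniform lower bound
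$2M_\xi(f)\ge-v(\xi,\gamma\xi)-v(\gamma\xi,\xi)$. The function
$\frac12(v(\xi,\eta)-v(\eta,\xi))$ belongs to $\mathscr F$ and is at most
$v$ by \eqref{eq:slack}. Thus $\inf J$ is finite.

Along a minimizing sequence all $M_\xi$ are bounded, so that
$-v(\eta,\xi)-C\le f(\xi,\eta)\le v(\xi,\eta)+C$. As $P$ is countable, a
subsequence converges pointwise. The limit lies in $\mathscr F$, and it is a
minimizer by \eqref{eq:L} and Fatou's lemma. The last assertion follows from
\eqref{eq:L}.
\end{proof}

Fix a minimizer $f$. Let $\varphi(\xi,\cdot)$ be the least concave majorant
of $f(\xi,\cdot)$ on $I_\xi$. It is finite and equivariant, and
$L^f_\xi(c)=\sup_{x\in I_\xi}(\varphi(\xi,x)-cx)$. Put
$$b(\xi,\eta):=\varphi(\xi,\eta)+\varphi(\eta,\xi)\ge0 .$$
This function is $\Gamma$-invariant. We call the pair $(\xi,\eta)$
\emph{tight} if $b(\xi,\eta)=0$.

A finite concave function is bounded below on compact intervals, so the
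invariant function $\varphi-v$ is bounded below. By \eqref{eq:slack}, for
every $R$ only finitely many orbits of pairs satisfy $b\le R$. In particular
there are finitely many orbits of tight pairs, and $b\ge b_0>0$ on the other
pairs. For each $\xi$, the points tight with $\xi$ form a closed discrete
subset of $\AL_\xi$.

\begin{Proposition}\label{prop:vertices}
Each $\varphi(\xi,\cdot)$ is continuous and piecewise affine. Call its break
points, together with the endpoints of $I_\xi$, the \emph{corners} at $\xi$.
If $\eta$ is a corner at $\xi$, then $\eta\in P$, the pair $(\xi,\eta)$ is
tight, and $\xi$ is a corner at $\eta$.
\end{Proposition}

\begin{proof}
The function $f_1=\varphi-b/2$ belongs to $\mathscr F$, and
$L^{f_1}_\xi\le L^f_\xi$. By minimality and continuity, equality holds on
the support of $\mu_\xi$, hence everywhere by \eqref{eq:period}. The pairs
which are not tight contribute at most $L^f_\xi(c)-b_0/2$ to the supremum
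$L^{f_1}_\xi(c)$. Therefore
$$\sup_{x\in I_\xi}\big(\varphi(\xi,x)-cx\big)=
\sup_{\eta\,:\,b(\xi,\eta)=0}\big(\varphi(\xi,\eta)-c\eta\big)
\qquad\text{for all }c\in\RR.$$
For a spike, letting $c\to\pm\infty$ shows that the endpoints of $I_\xi$ are
tight with $\xi$. For a cusp, the set of points tight with $\xi$ is nonempty
and periodic. If $c$ is the slope of the chord between two consecutive such
points, then by concavity the right-hand supremum is attained at these two
points. So $\varphi(\xi,\cdot)$ is affine between them. This proves
everything except the symmetry.

Suppose that $\eta_0$ is a corner at $\xi_0$, but $\xi_0$ is not a corner at
$\eta_0$. We may assume $\xi_0\in P_0$. Let $\chi$ be $1$ on the orbit of
$(\xi_0,\eta_0)$, $-1$ on that of $(\eta_0,\xi_0)$, and $0$ elsewhere. Then
$f_1+t\chi\in\mathscr F$ for all $t\in\RR$. For all but countably many $c$,
the function $\varphi(\xi,x)-cx$ has its maximum at a single corner
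$\eta_\xi(c)$. This corner also maximizes $f_1(\xi,\eta)-c\eta$, and the
values at all other $\eta$ are smaller by a definite amount, because tight
points are discrete and $b\ge b_0$ elsewhere. Since
$|L^{f_1+t\chi}_\xi-L^{f_1}_\xi|\le|t|$, dominated convergence gives
$$\ddt J(f_1+t\chi)=\sum_{\xi\in P_0}\int\chi\big(\xi,\eta_\xi(c)\big)\,
\D\mu_\xi(c).$$
The integrand is never $-1$. For $\xi=\xi_0$ it equals $1$ on a nonempty
open set, which in the cusp case is $6\kappa_{\xi_0}$-periodic by
\eqref{eq:period}. So the derivative is positive, contradicting the
minimality of $f_1$.
\end{proof}

\subsection{A system of disjoint crooked planes}

Let $\E$ be the set of unoriented lines $(\xi,\eta)$ such that $\eta$ is a
corner at $\xi$. It consists of finitely many $\Gamma$-orbits. Every point
of $P$ is an endpoint of some $e\in\E$; for cusps, note that
$\varphi(\xi,\cdot)$ is not affine, by \eqref{eq:period}.

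For $e=(\xi,\eta)\in\E$, choose an affine majorant $\ell$ of
$\varphi(\xi,\cdot)$ touching it only at $\eta$, and an affine majorant
$\ell'$ of $\varphi(\eta,\cdot)$ touching it only at $\xi$. Tightness gives
$\ell(\eta)=-\ell'(\xi)$. By \eqref{eq:comp}, there is then a unique
$Y_e\in\g$ with $Y_e[\xi,\cdot]=\ell$ and $Y_e[\eta,\cdot]=\ell'$. We make
these choices so that $Y_{\gamma e}=\gamma\bullet Y_e$, and set
$\mathcal C_e:=Y_e+\mathcal C(e)$. The next lemma is a form of the
disjointness criterion for crooked planes \cite{dg2,bcfg}.

\begin{Lemma}\label{lem:disjoint}
Distinct lines $e,e'\in\E$ are disjoint in $\HH^2$, and
$\mathcal C_e\cap\mathcal C_{e'}=\emptyset$. The side of $\mathcal C_e$
containing $\mathcal C_{e'}$ corresponds to the side of $e$ containing $e'$.
\end{Lemma}

\begin{proof}
If $\xi\ne\xi'$ are endpoints of $e$ and $e'$ respectively, then
$$(Y_e-Y_{e'})[\xi,\xi']=Y_e[\xi,\xi']+Y_{e'}[\xi',\xi]>b(\xi,\xi')\ge0,$$
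since equality in the middle would force $e=(\xi,\xi')=e'$. By bilinearity,
\begin{equation}\label{eq:link}
\ip{(Y_e-Y_{e'})q}{q'}>0\qquad\text{for }q\in\bar e,\ q'\in\bar e',
\end{equation}
unless $q=q'$ is a common ideal endpoint. The left-hand side vanishes when
$q=q'$, so $e\cap e'=\emptyset$.

Suppose $Y\in\mathcal C_e\cap\mathcal C_{e'}$, with $(Y-Y_e)q=-tq$ and
$(Y-Y_{e'})q'=-t'q'$. The left-hand side of \eqref{eq:link} then equals
$(t+t')\ip q{q'}\le0$. So $q=q'$ is a common endpoint $\xi$, and
$Y_e-Y_{e'}$ fixes $\xi$. The majorants $Y_e[\xi,\cdot]$ and
$Y_{e'}[\xi,\cdot]$ thus have the same slope. Both touch
$\varphi(\xi,\cdot)$, so they coincide and $e=e'$, a contradiction.

Finally, let $q'\in e'$, with infinitesimal rotation $R_{q'}$. The point
$Y_{e'}+tR_{q'}$ belongs to $\mathcal C_{e'}$, and
$\pi(Y_{e'}+tR_{q'}-Y_e)\to q'$ as $t\to+\infty$. This gives the last
assertion.
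\end{proof}

\begin{Lemma}\label{lem:locfin}
The family $(\mathcal C_e)_{e\in\E}$ is locally finite in $\g$.
\end{Lemma}

\begin{proof}
Fix $e\in\E$ and let $Y\in\mathcal C_{\gamma e}$. For some
$q\in\gamma\bar e$ we have $(Y-Y_{\gamma e})q=-tq$ with $t\ge0$, whence
$$\|Y(o)\|\ge\frac{\ip{Yq}{o}}{|\ip qo|}\ge
\frac{\ip{Y_{\gamma e}\,q}{o}}{|\ip qo|}.$$
The last ratio is a weighted mean of its values at the endpoints of
$\gamma e$. At an endpoint $\gamma\xi$, it is the component of
$Y_{\gamma e}$ along the line from $\gamma\xi$ through $o$. Let $x$ be the
far end of the line from $\xi$ through $\gamma^{-1}o$. We have $x\in I_\xi$,
because $U$ lies in the convex hull of $P$. Since
$Y_{\gamma e}-X=\gamma_*(Y_e-X)$ and $X$ is $k$-lipschitz, we obtain, for
one of the endpoints $\xi$ of $e$,
$$\|Y(o)\|+\|X(o)\|\ge\big(Y_e[\xi,x]-v(\xi,x)\big)
+|k|\,d\big(p(\xi,x),\gamma^{-1}o\big).$$
The first term on the right is bounded below on $I_\xi$, and for a cusp it
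tends to $+\infty$ with $|x|$ by \eqref{eq:cusp}. So a bound on $Y$ gives a
bound on $x$ and then on $\gamma^{-1}o$, leaving finitely many $\gamma$.
\end{proof}

\subsection{The lines fill the surface}

Let $\Sigma\subset\HH^2$ be the closed convex hull of $P$. Its boundary
lines join adjacent spikes, so they belong to $\E$. The surface
$\Gamma\backslash\Sigma$ has finite area, and we complete the finite system
of disjoint arcs $\Gamma\backslash\E$ to an ideal triangulation of it, with
vertices in $\Gamma\backslash P$. Let $B$ be the maximum of $b$ on the edges
of this triangulation.

\begin{Proposition}\label{prop:fill}
The closure $T$ of any component of $\Sigma\smallsetminus\bigcup\E$ is an
ideal polygon with finitely many sides.
\end{Proposition}

\begin{proof}
The convex set $T$ is a union of lifted triangles. At a vertex $\eta$ of
$T$, finitely many of them fill the sector between two consecutive lines of
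$\E$ issued from $\eta$. So all other vertices of $T$ lie in a closed
interval of $\AL_\eta$ on which $\varphi(\eta,\cdot)$ agrees with an affine
function $\ell_\eta$.

Place one vertex at $\infty$, with adjacent vertices $\eta_-<\eta_+$, and
set $b_\eta=b(\infty,\eta)$. Choose $Y\in\g$ with
$Y[\infty,\cdot]=\ell_\infty$. For each other vertex $\eta$, the affine
function $\ell_\eta-Y[\eta,\cdot]$ on $\AL_\eta$ takes the value $b_\eta$ at
$\infty$, so it has the form $x\mapsto b_\eta+c_\eta/(x-\eta)$. Since
$b(\eta,\eta')=\ell_\eta(\eta')+\ell_{\eta'}(\eta)$, we get
\begin{equation}\label{eq:telescope}
c_{\eta'}-c_\eta=(\eta'-\eta)\big(b_\eta+b_{\eta'}-b(\eta,\eta')\big).
\end{equation}
As $b_{\eta_\pm}=0$, it follows that $c_{\eta_+}\le c_{\eta_-}$.

Exhaust $T$ by an increasing sequence of finite polygons $T_n$, each a union
of triangles which includes all those of $T$ at $\infty$. Let
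$\eta_-=\eta_0<\dots<\eta_m=\eta_+$ be the real vertices of $T_n$. Let $Z_n$
be the union of the intervals $[\eta_i,\eta_{i+1}]$ with
$(\eta_i,\eta_{i+1})\notin\E$. Summing \eqref{eq:telescope}, and recalling
that $b=0$ on $\E$, we find
\begin{equation}\label{eq:sum}
\sum_i(\eta_{i+1}-\eta_i)(b_{\eta_i}+b_{\eta_{i+1}})
\le B\operatorname{Leb}(Z_n).
\end{equation}

We claim that $\operatorname{Leb}(Z_n)\to0$. The stabilizer $\Gamma_T$ of
$T$ acts freely on the tree dual to the triangulation of $T$, with finite
quotient, so it is finitely generated. The sets $Z_n$ decrease. A point of
their intersection lies beneath infinitely many nested edges, which shrink
to it by local finiteness. Infinitely many of these edges are in one
$\Gamma_T$-orbit, so the point belongs to the limit set of $\Gamma_T$. This
limit set lies in $[\eta_-,\eta_+]\cup\{\infty\}$. Now the limit set of a
finitely generated Fuchsian group is either the whole circle or of Lebesgue
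measure zero (see \cite{bea}). This proves the claim.

Every real vertex $\eta$ of $T$ is an endpoint of a side
$(\eta,\eta')\in\E$ of $T$ with $\eta'\ne\infty$, and this is a side of
$T_n$ for large $n$. All terms in \eqref{eq:sum} are nonnegative, so
$b_\eta=0$. Thus all real vertices of $T$ are tight with $\infty$, and
$[\eta_-,\eta_+]$ contains only finitely many such points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crooked}]
By Proposition~\ref{prop:fill}, each component of
$\HH^2\smallsetminus\bigcup\E$ is a finite ideal polygon or a half-plane.
Since $\Gamma$ is torsion-free and acts freely on $\E$, it acts freely on
the tree dual to $\E$, with finite quotient.

By Lemmas \ref{lem:disjoint} and~\ref{lem:locfin}, the $\mathcal C_e$ form
an invariant, locally finite family of disjoint separating surfaces in $\g$.
The half-spaces they bound satisfy the same inclusions as the corresponding
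half-planes of $\HH^2$. So the tree dual to this family is equivariantly
isomorphic to the tree dual to $\E$. Lift a spanning tree of the finite
quotient graph. The closures of the corresponding components of
$\g\smallsetminus\bigcup\mathcal C_e$ together form a fundamental domain for
$\Gamma^u$, bounded by finitely many of the disjoint crooked planes
$\mathcal C_e$.
\end{proof}

\end{document}
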